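\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\cat}{\mathscr C}
\newcommand{\E}{\mathscr E}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\Sk}{\mathcal S}
\newcommand{\kk}{\Bbbk}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\unit}{\mathbf 1}
\newcommand{\mt}{\mathsf t}
\newcommand{\ot}{\otimes}
\newcommand{\brk}[1]{\langle #1\rangle}
\newcommand{\modH}{\mathrm{mod}\text{-}H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\SO}{SO}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
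\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Invariants in finite tensor categories]{Kuperberg and Turaev--Viro invariants in arbitrary finite tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a graphical calculus on surfaces in framed 3-manifolds. With it we attach a non-compact framed 3-dimensional TQFT to every finite tensor category, with no pivotality or unimodularity assumption. The invariant of closed manifolds depends only on the Morita class of the category. For spherical categories it is the invariant of Costantino, Geer, Patureau-Mirand and Turaev. For modules over any finite dimensional Hopf algebra it is Kuperberg's non-involutory invariant, after a shift of the framing that does not depend on the algebra. It follows that Kuperberg's invariant is gauge invariant for all framed 3-manifolds, and is independent of the framing for spherical Hopf algebras.
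\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two of the oldest quantum invariants of 3-manifolds are the Turaev--Viro state sum of a spherical fusion category \cite{TV,BW} and Kuperberg's invariant of an involutory Hopf algebra \cite{Ku1}. Costantino, Geer, Patureau-Mirand and Turaev \cite{CGPT} showed that both are cases of one invariant $\K_\cat(M)$. Its input is a pivotal category with a non-degenerate two-sided modified trace and a chromatic morphism. Chromatic morphisms were later shown to exist in all spherical finite tensor categories, and $\K_\cat$ was extended to a non-compact TQFT \cite{CGPV1,CGPV2}. It has since been identified with the surgery invariant of the Drinfeld center, by Reina \cite{Re} for Hopf algebras and by Bridges, Cui and Geer \cite{BCG} for categories. The finite tensor categories in these topological results are all pivotal and unimodular.

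Kuperberg's second invariant \cite{Ku2} is defined for framed 3-manifolds and requires no hypothesis on the Hopf algebra. It has remained outside the categorical theory. Chang, Ng and Wang \cite[Question 1.1]{CNW} asked whether it depends only on the tensor category of modules. They proved this in genus one and for a family of genus two, and further cases, among them the Weeks manifold, are treated in \cite{CWZ}. For double balanced Hopf algebras and one framing of each manifold, Chang and Cui \cite{CC} expressed it through the Drinfeld double.

In this paper we remove the pivotal structure and the unimodularity from the main theorem of \cite{CGPT} and from its TQFT extension. The result applies to every finite tensor category and contains Kuperberg's framed invariant. The mechanism is the following. A surface in a framed 3-manifold inherits a vector field with zeros of index $\pm2$. The vector field replaces the pivotal structure. A strand colored by the distinguished invertible object ends at each zero, and the Radford isomorphism lets the other strands pass across it.

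Several ingredients are known. The Radford isomorphism for tensor categories is due to \cite{ENO}, its description by the Nakayama functor to \cite{FSS}, and twisted modified traces to \cite{GKP,SS}. One-sided chromatic maps for finite tensor categories were constructed in \cite{CGPV2}; we give a short proof that also covers multitensor categories. The link between the Radford isomorphism and 3-framings is due to Douglas, Schommer-Pries and Snyder \cite{DSS}. Through the cobordism hypothesis they obtain a 3-framed theory in dimension two for finite tensor categories, and in dimension three for separable ones. Two-dimensional string-net theories beyond the pivotal case appear in \cite{KST} and, closest to ours, in \cite{HSS}. Our handle maps are framed versions of those of \cite{CGPT,CGPV1}, and the use of a parallel handle to prove independence of choices is adapted from \cite{CGPT}.

\section{Main results and open problems}\label{S:main}

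\subsection{The functor $Z$}
Let $\cat$ be a rigid monoidal category, linear over a field $\kk$. The left dual $X^*$ comes with $\ev_X:X^*\ot X\to\unit$ and $\coev_X:\unit\to X\ot X^*$. We write $X^{[k]}$, $k\in\Z$, for the iterated duals, with $X^{[1]}=X^*$. An object in a formula stands for its identity morphism. Strictness conventions are in Section \ref{SS:strict}. An \emph{ideal} is a full subcategory closed under retracts and under tensoring with any object on either side. An object $G$ \emph{generates} an ideal containing it if the identity of each object of the ideal is a sum of morphisms factoring through $G$.

\begin{definition}\label{D:tc}
A \emph{twisted chromatic structure} on $\cat$ consists of an ideal $\I$ with a generator $G\ne0$, an invertible object $D$, and the following data.

(a) Perfect pairings of finite dimensional spaces
$\brk{\ ,\ }:\Hom(P,D)\times\Hom(\unit,P)\to\kk$, for $P\in\I$, such that $\brk{y\varphi,x}=\brk{y,\varphi x}$ for all morphisms $\varphi$ of $\I$.

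(b) A natural isomorphism $r_X:X\ot D\to D\ot X^{[4]}$ such that $r_{X\ot Y}=(r_X\ot Y^{[4]})(X\ot r_Y)$ and $r_D=q\Id$ for a scalar $q$. For $X\in\cat$, $P\in\I$, $x:\unit\to X\ot P$ and $y:X\ot P\to D$ we require
\begin{equation}\label{E:rot}
\brk{y',x'}=\brk{y,x},
\end{equation}
where $\hat y:P\to X^{[-1]}\ot D$ is the mate of $y$ and
\begin{align*}
x'&=(\ev_X\ot P\ot X^{[2]})(X^*\ot x\ot X^{[2]})\coev_{X^*}:\ \unit\to P\ot X^{[2]},\\
y'&=(D\ot\ev_{X^{[2]}})(r_{X^{[-1]}}\hat y\ot X^{[2]}):\ P\ot X^{[2]}\to D.
\end{align*}

(c) Morphisms $\chi_P:D\ot G^{**}\ot P\to G\ot P$, for $P\in\I$, such that for all $X\in\I$
\begin{equation}\label{E:chrom}
\sum_i(a_i\ot P)\,\chi_P\,(b_i\ot P)=\Id_{X\ot P}.
\end{equation}
Here $a_i:G\to X$ and $b_i:X\to D\ot G^{**}$ are the mates of dual bases $x_i:\unit\to X\ot G^*$ and $y_i:X\ot G^*\to D$.
\end{definition}

A \emph{framed surface} is a closed oriented surface $\Sigma$ with a fibrewise injective linear map $f:T\Sigma\to\R^3$. A \emph{framed cobordism} from $\partial_-N$ to $\partial_+N$ is a compact oriented 3-manifold $N$ with $\partial N=\partial_-N\sqcup\partial_+N$ and a positive trivialization $f:TN\to\R^3$. We orient $\partial_-N$ by the outward normal and $\partial_+N$ by the inward normal. Cobordisms are taken up to diffeomorphism and homotopy of $f$, both relative to the boundary. Those in which every component meets $\partial_-N$ form a symmetric monoidal category $\mathrm{Cob}^{\mathrm{fr}}_{\mathrm{nc}}$.

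\begin{theorem}\label{T:TQFT}
A twisted chromatic structure determines a symmetric monoidal functor $Z$ from $\mathrm{Cob}^{\mathrm{fr}}_{\mathrm{nc}}$ to finite dimensional vector spaces. It does not depend on $G$ or $\chi$. Changing the framing of $N$ inside a ball by a generator of $\pi_3(\SO(3))$ multiplies $Z(N)$ by $q^{\pm1}$, with a sign independent of $\cat$.
\end{theorem}

\subsection{The invariant $\K$}
Give the unit ball $B^3\subset\R^3$ and its boundary $S^2$ the standard framing. The linear form $\mt=Z(B^3)$ on $Z(S^2)$ is non-zero, and we fix a vector $O$ with $\mt(O)=1$. Fix also a framing $f_0$ of $S^3$ that is standard on $B^3$, and let $B'$ be the complementary ball. Given a closed connected framed 3-manifold $(M,f)$, embed $B'$ in $M$ and deform $f$ to agree with $f_0$ there. The complement $M^\circ$ is a cobordism from $S^2$ to $\emptyset$. Put
$$\K_\cat(M,f)=Z(M^\circ)(O).$$

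\begin{theorem}\label{T:K}
The scalar $\K_\cat(M,f)$ depends only on the diffeomorphism class of $(M,f)$, with $f$ taken up to homotopy. A pivotal category with a non-degenerate m-trace and a chromatic morphism, as in \cite[Theorem 2.4]{CGPT}, has a twisted chromatic structure with $D=\unit$. In this case $\K_\cat(M,f)$ equals the invariant $\K_\cat(M)$ of \cite{CGPT} for every $f$.
\end{theorem}

Theorems \ref{T:TQFT} and \ref{T:K} are proved in Section \ref{S:handles}.

\subsection{Finite tensor categories}
Finite tensor and multitensor categories are understood as in \cite{EGNO}, over an algebraically closed field of any characteristic. Our main theorem, proved in Section \ref{S:Morita}, says that for them no further hypothesis is needed.

\begin{theorem}\label{T:main}
Every finite tensor category $\cat$ has a twisted chromatic structure on its ideal of projective objects, and the triple $(D,\brk{\ ,\ },r)$ is unique up to isomorphism. Hence $\cat$ determines a non-compact framed TQFT. The invariant $\K_\cat(M,f)$ does not depend on $O$, and depends only on the Morita class of $\cat$.
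\end{theorem}

By \cite[Theorem 8.12.3]{EGNO}, the last statement means that $\K_\cat$ depends only on the Drinfeld center of $\cat$ as a braided category. If $q=1$, for example if $\cat$ is unimodular, then $\K_\cat$ is an invariant of spin manifolds. In general the framing cannot be dropped: $\K_\cat(S^3,f)$ runs through all powers of $q$, and $q\ne1$ for the Taft algebras.

\subsection{Hopf algebras and Kuperberg's invariant}
Let $\modH$ be the category of finite dimensional right modules over a finite dimensional Hopf algebra $H$, with scalars extended to an algebraic closure. Let $\Ku_H(M,f)$ be the invariant of \cite{Ku2}. Section \ref{S:Hopf} recalls its definition and proves the following.

\begin{theorem}\label{T:Ku}
For every closed connected framed 3-manifold $(M,f)$ there is a framing $f'$, equal to $f$ outside a ball, such that
$$\Ku_H(M,f)=\K_{\modH}(M,f')$$
for all finite dimensional Hopf algebras $H$.
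\end{theorem}

We do not compute the integer by which $f'$ differs from $f$. It compares two normalizations of the Hopf degree, and the applications use only its independence of $H$. Theorems \ref{T:K}, \ref{T:main} and \ref{T:Ku} give at once:

\begin{corollary}
Let $(M,f)$ be a closed connected framed 3-manifold.
\begin{enumerate}
\item $\Ku_H(M,f)$ depends only on the Morita class of $\modH$. In particular it is a gauge invariant of $H$ over any field, and it is determined by the braided category of modules over the Drinfeld double.
\item If $H$ is pivotal, unimodular and unibalanced, then $\Ku_H(M,f)$ is independent of $f$ and equals the invariant $\K_{\modH}(M)$ of \cite{CGPT}.
\end{enumerate}
\end{corollary}

Part (1) answers \cite[Question 1.1]{CNW}. Part (2) answers the two questions at the end of \cite[Section 2.5]{CGPT}. They are stated there for left modules; this reverses the tensor product, and so amounts to the opposite orientation convention.

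\subsection{Open problems}
Sawin \cite{Sa} conjectured an explicit surgery formula for $\Ku_H$ in terms of the double of $H$. We prove that the double determines $\Ku_H$, but we do not prove the formula. A framed version of \cite{BCG} may give it for all finite tensor categories. It would also be interesting to compare the spaces $Z(\Sigma)$ with those of \cite{DSS}, and to decide when a twisted pivotal structure in the sense of \cite{HSS} makes $Z$ descend to oriented cobordisms.

\section{The algebraic setup}

\subsection{Strict duals}\label{SS:strict}
We assume that $\cat$ is strict, that $X\mapsto X^*$ is bijective on objects, and that $(X\ot Y)^*=Y^*\ot X^*$ with the nested duality morphisms. Then $\sigma=(-)^{**}$ is a strict monoidal automorphism. For the invertible object $D$ we also assume
$$D^{**}=D,\qquad \ev_{D^*}=\coev_D^{-1},\qquad \coev_{D^*}=\ev_D^{-1}.$$
To arrange this, replace the objects by words in the letters $D$, $D^*$ and $(X,k)$, where $(X,k)$ represents a $k$-fold dual of $X$. This model maps to any other strict model by an equivalence preserving all the structure strictly, so the choice of model does not matter.

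\begin{lemma}\label{L:sigma}
If $r_X:X\ot D\to D\ot\sigma^2X$ is a natural isomorphism, multiplicative as in Definition \ref{D:tc}(b), then $\sigma(r_X)=r_{\sigma X}$.
\end{lemma}
\begin{proof}
The mates $\hat r_X:D^*\ot X\ot D\to\sigma^2X$ form a monoidal isomorphism between two monoidal functors. By our conventions both functors commute strictly with duals. A monoidal isomorphism respects duals, so $\hat r_{X^*}=(\hat r_X^{\,*})^{-1}$. Apply this twice.
\end{proof}

\subsection{Finite multitensor categories}
Let $\E$ be a finite multitensor category. Write $\unit=\bigoplus_i\unit_i$ with $\unit_i$ simple, and put $\E_{ij}=\unit_i\ot\E\ot\unit_j$. We assume that $\E$ is indecomposable, that is, all $\E_{ij}$ are non-zero. The projective objects form an ideal and coincide with the injective objects \cite[Sections 4.2 and 6.1]{EGNO}.

\begin{proposition}\label{P:exist}
The projective ideal of $\E$ has a twisted chromatic structure, and $(D,\brk{\ ,\ },r)$ is unique up to isomorphism.
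\end{proposition}
\begin{proof}
Choose a projective generator $G$ and identify $\E$, by $\Hom(G,-)$, with the left modules over a self-injective algebra $A$. Below, $P$ is any projective object. We use repeatedly that $X\mapsto\Hom(-,X)$, restricted to projective objects, is fully faithful.

\emph{The pairing.} The Nakayama functor $\mathsf N X=\Hom_A(X,A)^*$ is an equivalence, and $\Hom(P,\mathsf NX)\cong\Hom(X,P)^*$. Thus $D=\mathsf N\unit$ has a pairing as in (a), and (a) determines $D$ and the pairing up to a unique isomorphism. Moreover
$$\Hom(P,D\ot X^{**})\cong\Hom(P\ot X^*,D)\cong\Hom(\unit,P\ot X^*)^*\cong\Hom(X,P)^*.$$
So $\mathsf N\cong D\ot\sigma(-)$. Hence $D\ot-$ is an equivalence and $D$ is invertible.

\emph{The isomorphism $r$.} The map $x\mapsto x'$ is bijective and natural in $X$ and $P$. Its inverse transpose is a natural bijection
$$\Hom(P,X^{[-1]}\ot D)\cong\Hom(X\ot P,D)\longrightarrow\Hom(P\ot X^{[2]},D)\cong\Hom(P,D\ot X^{[3]}).$$
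It is therefore composition with a unique natural isomorphism $r_{X^{[-1]}}$, and \eqref{E:rot} holds. Rotating the leg $X\ot Y$ of a morphism $\unit\to X\ot Y\ot P$ is the same as rotating $X$ and then $Y$. By uniqueness, $r$ is multiplicative.

Since $D$ commutes with each $\unit_i$, we have $D=\bigoplus D_i$ with $D_i$ invertible in $\E_{ii}$. So $r_D$ is a scalar $q_i$ on $D_i\ot D_i$. Naturality of $r$ with respect to the morphism $r_X$ reads
$$(r_D\ot\sigma^4X)(D\ot r_{\sigma^2X})(r_X\ot D)=(D\ot\sigma^2(r_X))(r_X\ot D)(X\ot r_D).$$
Taking $0\neq X\in\E_{ij}$ and using Lemma \ref{L:sigma}, we get $q_i=q_j$. This proves (b).

\emph{The morphism $\chi_P$.} The functor $X\mapsto X\ot P$ is exact, so it is $B\ot_A-$ for a bimodule $B$ that is projective as a right module. Its values are projective, hence
$$\Ext^1_{A\text{-}A}(B,\Hom_\kk(X,Y))\cong\Ext^1_A(B\ot_AX,Y)=0 .$$
As $\kk$ is algebraically closed, every simple bimodule has the form $\Hom_\kk(X,Y)$. So $B$ is a projective bimodule (this criterion goes back to Auslander and Reiten), and the multiplication $B\ot_\kk A\to B$ splits. In other words, the evaluation map
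$$(G\ot P)\ot_\kk\Hom(G,X)\longrightarrow X\ot P$$
has a section natural in $X$. Write it as $\sum_i s_i\ot a_i$ with $s_i:X\ot P\to G\ot P$, so that $\sum_i(a_i\ot P)s_i=\Id$. The pairing identifies $\Hom(G,X)^*$ with $\Hom(X,D\ot G^{**})$, and the linear map $b_i\mapsto s_i$ is natural in $X$. By the Yoneda lemma there is one morphism $\chi_P$ such that $s_i=\chi_P(b_i\ot P)$ for all $X$. This is \eqref{E:chrom}.
\end{proof}

\section{Graphs on framed surfaces}

In this section and the next, $\cat$ has a twisted chromatic structure.

\subsection{Poles and colors}
Call $o=(1,0,0)$ the north pole of $S^2$. Identify $S^2\setminus o$ with the plane by an oriented stereographic chart, and let $w$ be the constant upward vector field. It has index $2$ at $o$. Let $\rho$ be the meridian given by the upward ray from the origin, and let $\xi\in T_oS^2$ point along $\rho$.

A framed surface $(\Sigma,f)$ has a Gauss map $\nu:\Sigma\to S^2$, where $\nu(p)$ is the positive unit normal of $f(T_p\Sigma)$. We call $f$ \emph{regular} if $o$ is a regular value of $\nu$. The points of $\nu^{-1}(o)$ are the \emph{poles}, and the local degree of $\nu$ gives each a sign. Away from the poles we have the nowhere zero vector field $v=f^{-1}(w\circ\nu)$. It has index $\pm2$ at a pole of sign $\pm$. Since $S^2\setminus o$ is contractible, a framing without poles is the same thing, up to homotopy, as its field $v$.

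We consider oriented ribbon graphs in $\Sigma$ whose edges enter the coupons at the bottom and leave at the top. Exactly one edge, called the \emph{tail}, ends at each pole. It leaves the pole in the direction $d\nu^{-1}(\xi)$, and is oriented towards a positive pole and away from a negative one. Every other point of the graph has a tangent direction (upward on a coupon). A \emph{lift} at this point is a number $\theta\in\R$ such that this direction is $v$ turned counterclockwise by $2\pi\theta$.

A \emph{coloring} assigns an object to each lift at each point of an edge, and a morphism with matching source and target to each lift on a coupon. It is locally constant, and
$$\text{color}(\theta+1)=\sigma^{-1}\,\text{color}(\theta).$$
As $\sigma D=D$, an edge can have the color $D$ for all lifts. We call it a $D$-edge, and require all tails to be $D$-edges. An $\I$-edge is an edge with colors in $\I$; note that an ideal is closed under duals. From now on, a \emph{graph} is a colored graph with an $\I$-edge on each component of $\Sigma$.

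The part of a graph in a disc without poles is evaluated by the graphical calculus of rigid categories \cite{FY}. Choose a chart and deform $v$ to the upward field, carrying the lifts along. A vertical piece of an edge with lift $\theta\in\frac12\Z$ and color $X$ then stands for $X^{[2\theta]}$, which does not depend on the lift. Extrema stand for $\ev$ and $\coev$, and an upright coupon stands for its color at $\theta=0$. Another deformation of $v$ changes the value by a power of $\sigma$.

A $D$-edge may \emph{cross over} another edge. By this we mean a coupon colored by $r$ if the lower edge passes from the left of the $D$-edge to its right, and by $r^{-1}$ otherwise. This is a legitimate color by Lemma \ref{L:sigma}. The color of the lower edge on the right of the $D$-edge is $\sigma^2$ of its color on the left.

\begin{definition}
The \emph{skein space} $\Sk(\Sigma,f)$ is spanned by graphs, modulo the following relations.
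\begin{enumerate}
\item Isotopies fixed near the poles.
\item Linear relations which hold after evaluation in a disc without poles, provided that some $\I$-edge on the same component is not contained in the disc.
\item The \emph{pole move}: an edge is pushed across a pole and then passes under its tail.
\end{enumerate}
\end{definition}

In a pole move the rotation number of the edge changes by $\pm2$, and the new crossing compensates for this. Indeed, at the pole of $S^2$, an upward edge on the far left of the plane is replaced by an edge that makes two counterclockwise turns and passes under the tail from right to left. At a negative pole both the index and the direction of the tail are reversed. Clearly $\Sk$ takes disjoint unions to tensor products.

\begin{lemma}\label{L:D}
The following hold in $\Sk(\Sigma,f)$.
\begin{enumerate}
\item A $D$-edge can be slid over any part of a graph, away from the poles.
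\item Two adjacent antiparallel $D$-edges can be reconnected by a saddle move, and a small $D$-circle can be erased.
\item A crossing $r^{\pm1}$ of two $D$-edges is $q^{\pm1}$ times its oriented smoothing.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take a chart in which the $D$-edge runs upward. Since $r$ is multiplicative and natural with respect to $\ev$ and $\coev$, a crossing is given by $r^{\pm1}$ at the object for which the lower edge stands, whatever the direction of that edge. So (1) is the naturality of $r$. Claim (2) is our convention on the duality morphisms of $D$, and (3) says $r_D=q\Id$.
\end{proof}

\subsection{Transport along a homotopy of framings}

\begin{proposition}\label{P:U}
A homotopy $h=(f_s)_{0\le s\le1}$ between regular framings of $\Sigma$ induces an isomorphism $U_h:\Sk(\Sigma,f_0)\to\Sk(\Sigma,f_1)$ with the following properties.
\begin{enumerate}
\item $U_h$ depends only on the homotopy class of the path $h$, and is compatible with concatenation. It changes a graph only in the support of $h$.
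\item If $f_s=(\psi_s)_*f_0$ for an isotopy $\psi_s$ of $\Sigma$ with $\psi_0=\Id$, then $U_h\Gamma=\psi_1(\Gamma)$.
\item Changing $h$ in a ball of $\Sigma\times[0,1]$ by a generator of $\pi_3(\SO(3))$ multiplies $U_h$ by $q^{\pm1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Perturb $h$ so that $o$ is a regular value of $\nu:\Sigma\times[0,1]\to S^2$. Then $L=\nu^{-1}(o)$ is a tangle, framed by $d\nu^{-1}(\xi)$ and oriented so that it rises at positive poles. The fields $v_s$ form a nowhere zero section $v$ of $T\Sigma$ over the complement of $L$, which turns twice along each oriented meridian of $L$.

Place a graph $\Gamma$ in $\Sigma\times0$. Frame its tails by $\partial/\partial s$ and bend them upward at the poles. There the framing becomes $d\nu^{-1}(\xi)$, so the tails continue into $L$ as framed oriented strands. Draw over $\Gamma$ a blackboard framed diagram of $L$, colored by $D$, with the same convention at the upper ends. These ends are the new tails. At a point $p$ of $\Gamma$ not lying under $L$, carry the lifts and their colors along $p\times[0,1]$. On the two sides of a crossing the carried lifts differ by $2$, by the same computation as for the pole move. So we obtain a graph on $(\Sigma,f_1)$, and $U_h\Gamma$ is its class.

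Apply to $(\Gamma,L,v)$ a generic ambient isotopy of $\Sigma\times[0,1]$ fixing $\Sigma\times1$. The diagram changes by isotopies, by slides of $L$ over $\Gamma$, by framed Reidemeister moves of $L$, and by passages of a strand under an upper end of $L$. The slides and Reidemeister moves hold by Lemma \ref{L:D}, and the passages are pole moves. (A pole move applied to the tail itself trades a curl for a turn of the tail around the pole.) The carried colors vary continuously outside the disc of each move, and inside it they are forced by the crossing rule. So $U_h\Gamma$ is unchanged.

In particular $U_h$ respects isotopies of $\Gamma$. It respects local relations, since the disc can be shrunk to avoid the diagram of $L$. A pole move on $\Gamma$ becomes a slide under a $D$-edge. Thus $U_h$ is defined on $\Sk(\Sigma,f_0)$.

A generic homotopy of $h$ gives a framed cobordism of $L$ relative to its ends, with $v$ defined on the complement. Such a cobordism is a sequence of isotopies, untwisted oriented saddles, and births or deaths of small $0$-framed circles. By Lemma \ref{L:D}(2) these preserve $U_h\Gamma$. Concatenating homotopies stacks the tangles, and a constant homotopy gives the identity. This proves (1) and shows that $U_h$ is invertible.

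For (2), use the ambient isotopy $(p,s)\mapsto(\psi_{s+u(1-s)}\psi_s^{-1}(p),s)$, $0\le u\le1$. It fixes $\Sigma\times1$ and carries $(\Gamma,h)$ to $\psi_1(\Gamma)$ with the constant homotopy. For (3), recall that $\pi_3(\SO(3))\to\pi_3(S^2)$ is an isomorphism. So the change adds a $\pm1$-framed unknot to $L$, and Lemma \ref{L:D} evaluates it.
\end{proof}

By (1), sufficiently small regular perturbations of any framing have canonically isomorphic skein spaces. We use this to define $\Sk(\Sigma,f)$ and $U_h$ without regularity assumptions.

\subsection{Two lemmas}
Let $P\in\I$, $x:\unit\to P$ and $y:P\to D$. Denote by $O(y,x)$ the graph on the standard sphere drawn along $\rho$, with a coupon $x$ in the southern hemisphere and a coupon $y$ in the northern one.

\begin{lemma}\label{L:sphere}
The graphs $O(y,x)$ span $\Sk(S^2)$, and there is a non-zero linear form $\mt$ on this space with $\mt(O(y,x))=\brk{y,x}$.
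\end{lemma}
\begin{proof}
In the chart, a graph is a planar graph with one $D$-leg going upward. A generic horizontal line crossing an $\I$-edge splits it into morphisms $x:\unit\to P$ and $y:P\to D$ with $P\in\I$. The graph equals $O(y,x)$ in $\Sk(S^2)$, and we assign it the value $\brk{y,x}$. By Definition \ref{D:tc}(a) this does not depend on the line. Hence it is preserved by isotopies and local relations with small support, and these generate all the others.

In a pole move we may assume, after an isotopy, that the moving edge is the leftmost one on the line and that another crossing with the line is on an $\I$-edge. The move then replaces $(y,x)$ by $(y',x')$, and \eqref{E:rot} applies. Finally $\mt\neq0$ because $\coev_G\ne0$.
\end{proof}

\begin{lemma}\label{L:loc}
The space $\Sk(\Sigma,f)$ is finite dimensional. If $V$ is a non-empty open subset of one component of $\Sigma$, then $\Sk(\Sigma,f)$ is spanned by the graphs having an $\I$-edge that meets $V$. All relations between these graphs follow from the relations that leave untouched a piece of an $\I$-edge in $V$.
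\end{lemma}
\begin{proof}
Given $\Gamma$, choose a point $p$ on an $\I$-edge and an arc from $p$ to $V$ avoiding the poles. Let $\psi_s$ be an isotopy supported near the arc which pushes $p$ into $V$. Let $(p',\psi'_s)$ be a second choice such that $\psi_s$ is stationary near $p'$ and $\psi'_s$ is stationary near $\psi_1(p)$. The isotopies $\psi'_s\psi_1\Gamma$ and $\psi'_1\psi_s\Gamma$ connect $\psi_1\Gamma$ and $\psi'_1\Gamma$ to the same graph, and each fixes a piece of an $\I$-edge in $V$. Any two choices can be compared in this way with a third. So $\Gamma\mapsto\psi_1\Gamma$ is well defined modulo the restricted relations. It respects every relation with small support, since $p$ can be taken outside the support. This proves the claims on $V$.

Now take a cell decomposition of $\Sigma$ with the poles among its vertices. Push an $\I$-edge across each 1-cell, merge the edges crossing this cell, and factor the resulting edge through $G$. Then evaluate in each 2-cell. This exhibits $\Sk(\Sigma,f)$ as a quotient of a finite tensor product of spaces $\Hom(\unit,P)$ with $P\in\I$.
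\end{proof}

\section{Proof of Theorems \ref{T:TQFT} and \ref{T:K}}\label{S:handles}

Let $N$ be a framed cobordism. For $k=1,2,3$, a \emph{$k$-handle} in $N$ is a ball $Y\cong D^k\times D^{3-k}$ that misses $\partial_+N$ and meets $\partial_-N$ in its \emph{attaching region} $S^{k-1}\times D^{3-k}$. We write $N-Y$ for the cobordism left after removing it, with corners rounded.

Suppose instead that $N'\subset N$ is obtained by pushing $\partial_-N$ inward across a product region. The restrictions of $f$ to the moving surface form a homotopy. Its transport $\Sk(\partial_-N)\to\Sk(\partial_-N')$ is called the \emph{sweep}. For a compact surface $F$, a product structure on $F\times[0,1]$ is unique up to isotopy relative to the bottom and the sides \cite{Ce1,Wa}. So, by Proposition \ref{P:U}, sweeps are well defined, compose to sweeps, and commute with transport along homotopies of the framing of $N$.

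\subsection{The three models}

\emph{Index 3.} Here $Y$ is a ball component of $N$. Identify it with $B^3$, deform its framing to the standard one by a homotopy $h$, and put $Z_Y=\mt\circ U_h$ on the corresponding tensor factor. The fundamental group of the space of framings of $B^3$ is generated by a loop of rotations, which acts trivially by Proposition \ref{P:U}(2). So $Z_Y$ does not depend on $h$. By the same proposition and the connectedness of $\mathrm{Diff}^+(B^3)$ \cite{Ce1}, it does not depend on the identification. It clearly commutes with transport.

\emph{Index 2.} Take two disjoint unit balls in $\R^3$ centered on the axis $\R o$. The model handle is the part of their convex hull lying between them, with the standard framing. Its attaching region is a cylinder without poles. Removing the handle replaces the cylinder by a northern hemisphere at its south end and a southern hemisphere at its north end.

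A graph is in \emph{standard position} if it meets the cylinder in one edge, running north at the longitude of $\rho$, with color $P\in\I$. \emph{Cutting} replaces this edge by $\sum_iy_i\ot x_i$, where $y_i:P\to D$ and $x_i:\unit\to P$ are dual bases placed on the two hemispheres as in $O(y_i,x_i)$.

\emph{Index 1.} We construct the model together with a handle that cancels it. Let $Q$ be a half-ball whose flat face $E$ is a rectangle. Let $Y\subset Q$ be an unknotted 1-handle with feet $E_1$ (left) and $E_2$ (right) in $E$. Removing $Y$ replaces the feet by an annulus $A$. Let $Y^+$ be a 2-handle in $Q-Y$ whose attaching circle $\gamma$ runs horizontally from $E_1$ to $E_2$ and returns through $A$.

Frame $E$ without poles and with $v$ upward. Extend $v$ along $\gamma\cap A$ so that $\gamma$ has rotation number $-1$ relative to $v$. This is the rotation number of the equator of $S^2$ traversed with the north on its left. So, after a deformation creating no poles, we can give $Y^+$ the model framing, with the northern hemisphere glued on the right of $\gamma$. The rest of $A$ is a disc, in which $v$ must have total index $-2$ by the Poincar\'e--Hopf formula. Frame it with one negative pole. As $\pi_2(\SO(3))=0$, the framing extends over $Y$, and then over $Q$. We fix the extension over $Y$ below.

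A graph is in \emph{standard position} if it misses the feet and an upward edge with color $P\in\I$ passes just to the right of $E_2$. \emph{Drilling} puts a coupon $\chi_P$ on this edge. Its leg $G$ runs once counterclockwise around $\partial E_2$ and returns as the leg $G^{**}$. Its leg $D$ is the tail of the pole in $A$, and avoids $\gamma$. We regard the short segment of the edge $P$ as a part of the model.

Suppose that the graph in $E$ consists of this edge and an upward edge with color $X\in\I$ between the feet. Drill along $Y$, merge the two edges crossing $\gamma$ into one edge $X\ot G^*$, and cut along $Y^+$. The result lies in a disc $E'$. It has a coupon $y_i$ receiving the lower part of the edge $X$ and a coupon $x_i$ emitting the upper part, each joined to $\chi_P$ by a $G$-edge. The disc has two poles, in the same region of the graph: the tail of the positive one comes from $y_i$, and the tail of the negative one goes to $\chi_P$. A homotopy cancelling these poles joins the tails. The graph then evaluates to the left side of \eqref{E:chrom}, so it equals two parallel edges $X$ and $P$.

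Thus drilling followed by cutting acts on this graph as the transport along a homotopy, relative to $\partial E$, from the framing of $E$ to that of $E'$. The sweep across $Y\cup Y^+$ comes from another such homotopy, and the two differ by an element of $\pi_3(\SO(3))$. We choose the framing inside $Y$ so that this element is zero. This choice does not involve $\cat$. For the graphs just considered we now have
\begin{equation}\label{E:model}
\text{cutting}\circ\text{drilling}=\text{sweep}.
\end{equation}

\subsection{Maps associated with handles}
Let $\Gamma$ be a graph on $\partial_-N$ and let $Y$ be a $k$-handle with $k\in\{1,2\}$. An \emph{operation on $\Gamma$ along $Y$} is the following procedure. Identify $Y$ with the model, and choose a homotopy $h$ from $f$ to a framing that is the model one near $Y$. Represent $U_h\Gamma$ by a graph in standard position, drill or cut, and transport back along $h$ on $\partial_-(N-Y)$. We require that all modifications take place in a regular neighborhood of $Y$, called the \emph{support}, and that an $\I$-edge of $\Gamma$ crosses the boundary of the support. The result agrees with $\Gamma$ outside the support, and operations with disjoint supports commute.

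\begin{proposition}\label{P:handles}
There are linear maps $Z_Y:\Sk(\partial_-N)\to\Sk(\partial_-(N-Y))$, for all handles $Y$ of index $1$, $2$ or $3$, with the following properties.
\begin{enumerate}
\item They are natural under diffeomorphisms and commute with transport along homotopies of the framing of $N$.
\item In index $1$ and $2$, $Z_Y\Gamma$ is the result of any operation on $\Gamma$ along $Y$.
\item The maps of disjoint handles commute.
\item If $Y^+\subset N-Y$ is a handle of the next index that cancels $Y$, then $Z_{Y^+}Z_Y$ is the sweep across $Y\cup Y^+$.
\end{enumerate}
\end{proposition}
\begin{proof}
Index $3$ is done. We treat $k=2$ and then $k=1$, assuming the maps constructed in index $k+1$. Note that (1) and Proposition \ref{P:U}(2) allow us to move a $(k+1)$-handle by an isotopy.

\medskip\noindent\textbf{Step 1.} \emph{If $Y^+$ cancels the $k$-handle $Y$, then $Z_{Y^+}$ sends the result of any operation on $\Gamma$ along $Y$ to the sweep of $\Gamma$.}

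Both $Z_{Y^+}$ and the sweep commute with transport. So we may assume that $f$ is the model framing near $Y$ and that $\Gamma$ is in standard position. We may still deform $f$ and apply skein relations away from $Y$, since this commutes with cutting and drilling.

Let $k=2$. Deform $f$ so that $Y^+$ is one of the two unit balls of the model, say the northern one. Push all edges off the meridian opposite to $\rho$ in its northern hemisphere, by pole moves. The graph in this hemisphere then evaluates to one coupon $y:P\to D$. Cutting and applying $\mt$ leaves the coupon $\sum_i\brk{y,x_i}y_i=y$ on the remaining hemisphere. The sweep translates the hemisphere along the axis and gives the same graph. For the southern ball use $\sum_i\brk{y_i,x}x_i=x$.

Let $k=1$. The attaching circle of $Y^+$ crosses the annulus $A$ once. Isotope it to agree with $\gamma$ near $Y$, pushing any twisting out through the first foot. The identification of $Y$ with the model now extends to an embedding of $Q$. Since $Q$ deformation retracts onto $Y$, we can deform $f$ away from $Y$ to the model framing of $Q$. Push an $\I$-edge across the segment between the feet, merge all edges crossing this segment, and push the rest of the graph out of $E$. The claim is now \eqref{E:model}.

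\medskip\noindent\textbf{Step 2.} \emph{Independence of choices.}

Fix a $k$-handle $Y=D^k\times D^{3-k}$. Call a smaller handle in $Y$ \emph{straight} if it is a tubular neighborhood of a disc $D^2\times\{s\}$ (for $k=2$) or of a segment joining the two feet (for $k=1$). Let $\Gamma$ be a graph in general position with an $\I$-edge meeting the interior of the attaching region. Then there are operations on $\Gamma$ with arbitrarily thin straight supports. Perform one, sweep the rest of $Y$, and call the result $Z_Y\Gamma$.

Consider two such operations, along $Y_1$ and $Y_2$, and suppose first that their supports are disjoint. Between $Y_1$ and $Y_2$ lies a ball if $k=2$, and a thickened band if $k=1$. This is a $(k+1)$-handle $Y^+$ which cancels $Y_2$ in $N-Y_1$ and cancels $Y_1$ in $N-Y_2$. Perform both operations and apply $Z_{Y^+}$. By Step 1, the outcome is the sweep of the result of the first operation, and also the sweep of the result of the second. So the two values of $Z_Y\Gamma$ agree.

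In general, compare each operation with a very thin one placed just outside its support, at an $\I$-edge leaving that support. The two thin operations can be chosen disjoint. Hence $Z_Y\Gamma$ is independent of all choices. The two operations may use different pairs $(G,\chi)$, so it is independent of these too.

\medskip\noindent\textbf{Step 3.} \emph{The properties of $Z_Y$.}

Consider a skein relation that leaves untouched a piece of an $\I$-edge in the attaching region. It is a composition of relations supported in arbitrarily small discs. Each of these can be avoided by a thin operation placed at the untouched piece, and so preserves $Z_Y\Gamma$. By Lemma \ref{L:loc}, $Z_Y$ descends to $\Sk(\partial_-N)$. For $k=1$ we may apply the lemma to either foot; the two maps agree, as one sees on graphs with $\I$-edges in both feet.

Similarly, a homotopy of $f$ is homotopic to a concatenation of homotopies supported in small balls, each of which can be avoided. This proves (1). Property (2) is Step 2 applied in a slightly larger handle, since sweeps are invertible. For (3), use graphs with $\I$-edges in both attaching regions. Property (4) is Step 1.
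\end{proof}

\subsection{Proof of Theorem \ref{T:TQFT}}
We use the following form of Cerf's theorem; see \cite{Ce2,Ju}, and \cite{CGPV1} for its use in the non-compact setting. If every component of $N$ meets $\partial_-N$, then $N$ can be exhausted by successively removing collars and handles of index $1$, $2$ and $3$. Any two such decompositions are related by isotopies, by subdividing collars, by exchanging consecutive disjoint handles, and by inserting or deleting cancelling pairs of indices $(1,2)$ or $(2,3)$.

Put $Z(\Sigma,f)=\Sk(\Sigma,f)$, which is finite dimensional by Lemma \ref{L:loc}. Let $Z(N,f)$ be the composition of the sweeps and the maps $Z_Y$ of a decomposition. By Proposition \ref{P:handles}(1) it commutes with transport, so it is invariant under homotopies of $f$ relative to the boundary. An isotopy of the decomposition is a homotopy of the pulled back framing for a fixed decomposition, so by Proposition \ref{P:U}(2) it has no effect. Exchanges and cancellations are covered by Proposition \ref{P:handles}(3) and (4). Hence $Z(N,f)$ is well defined.

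Concatenating and juxtaposing decompositions shows that $Z$ is a symmetric monoidal functor. Independence of $(G,\chi)$ was shown in Step 2. A ball in $N$ can be moved into a collar, so the last claim is Proposition \ref{P:U}(3). \qed

\subsection{Proof of Theorem \ref{T:K}}
Two oriented embeddings of $B'$ in $M$ are isotopic. Two deformations of $f$ to $f_0$ on $B'$ differ by a loop of framings of $B'$. This loop is homotopic to $R_s\circ f_0$ for a loop $R_s$ in $\SO(3)$, and acts trivially on $\Sk(S^2)$ by Proposition \ref{P:U}(2). As $Z$ commutes with transport, $\K_\cat(M,f)$ is well defined.

Now let $\cat$ satisfy the hypotheses of \cite[Theorem 2.4]{CGPT}, and take a strict pivotal model, so that $\sigma=\Id$. Put $D=\unit$, $r=\Id$, and let $\brk{y,x}$ be the m-trace of $xy$. The left partial trace of $xy$ equals the right partial trace of $x'y'$, so \eqref{E:rot} follows from the two partial trace properties of an m-trace. Formula \eqref{E:chrom} is \cite[Lemma 5.6]{CGPT}, with $\chi_P$ the morphism denoted $\widetilde d_P$ there.

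In this case the lifts and the $D$-edges can be forgotten, and all transports are identities. The form $\mt$ is the invariant $F'$ of spherical graphs in \cite{CGPT}. Cutting is the cutting of that paper, and drilling turns the belt circle of a 1-handle from red to blue. Take for $O$ the graph used there. A Heegaard splitting $M=H_\alpha\cup H_\beta$ decomposes $M^\circ$ into 1-handles whose belt circles are the $\beta$-circles, 2-handles attached along the $\alpha$-circles, and one 3-handle. For this decomposition, $Z(M^\circ)(O)$ is the definition of $\K_\cat(M)$. \qed

\section{Proof of Theorem \ref{T:main}}\label{S:Morita}

Existence and uniqueness are given by Proposition \ref{P:exist}. For Morita invariance we color graphs by a Morita context, an idea that appears for fusion categories in \cite{Mu}. Let $\E$ be an indecomposable finite multitensor category.

\begin{lemma}
The space $\Sk_\E(S^2)$ is one-dimensional. In particular $\K_\E$ does not depend on $O$.
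\end{lemma}
\begin{proof}
Let $\mt'$ be a linear form on this space. The pairing $\mt'(O(y,x))$ is natural in $P$. By the Yoneda lemma it equals $\brk{uy,x}$ for some $u\in\End(D)$, and $u$ is a scalar $u_i$ on $D_i$. Take a non-zero projective $X\in\E_{ij}$, let $x=\coev_X$, and choose $y$ with $\brk{y,x}\neq0$. We have $X\ot X^*\in\E_{ii}$ and $X^*\ot X^{**}\in\E_{jj}$, so the pole move gives $u_i\brk{y,x}=u_j\brk{y',x'}$. By \eqref{E:rot}, $u_i=u_j$. Thus $\mt'$ is a multiple of $\mt$.
\end{proof}

\begin{lemma}\label{L:corner}
$\K_\E=\K_{\E_{ii}}$ for every $i$.
\end{lemma}
\begin{proof}
The object $D_i$, with the restrictions of the pairing and of $r$, is the triple associated with $\E_{ii}$. Regard an $\E_{ii}$-colored graph as an $\E$-colored graph by putting in each complementary region a coupon with the projection $\unit\to\unit_i\to\unit$. These coupons pass through $D$-edges and reduce their color to $D_i$. This defines maps $\Sk_{\E_{ii}}(\Sigma)\to\Sk_\E(\Sigma)$ which commute with transport, with cutting and with $\mt$.

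They also commute with drilling. Indeed, the two sides of the new $G$-loop belong to the regions around the two feet, and both regions carry the projection. So only the summand $\unit_i\ot G\ot\unit_i$ and the corresponding component of $\chi_P$ contribute. This summand is a projective generator of $\E_{ii}$. Taking $X,P\in\E_{ii}$ in \eqref{E:chrom} shows that this component satisfies \eqref{E:chrom} in $\E_{ii}$. It remains to compute $\K_\E$ with a vector $O$ coming from $\E_{ii}$.
\end{proof}

Suppose that $\cat'$ is Morita equivalent to $\cat$. Then $\cat'$ is the category of module endofunctors of an indecomposable exact $\cat$-module category $\mathscr M$, with reversed composition. The module endofunctors of $\cat\oplus\mathscr M$, with reversed composition, form a finite multitensor category $\E$ \cite[Sections 7.11 and 7.12]{EGNO}. It is indecomposable, with $\E_{11}\simeq\cat$ and $\E_{22}\simeq\cat'$. By Lemma \ref{L:corner}, $\K_\cat=\K_\E=\K_{\cat'}$. \qed

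\section{Hopf algebras and the Kuperberg invariant}\label{S:Hopf}

\subsection{Hopf algebra preliminaries}
Let $H$ be a finite dimensional Hopf algebra with antipode $S$. Choose $\Lambda\in H$ and $\lambda\in H^*$ with
$$\Lambda h=\epsilon(h)\Lambda,\qquad\lambda(h_{(1)})h_{(2)}=\lambda(h)1,\qquad\lambda(\Lambda)=1.$$
Define the grouplike elements $\alpha\in H^*$ and $g\in H$ by $h\Lambda=\alpha(h)\Lambda$ and $h_{(1)}\lambda(h_{(2)})=\lambda(h)g$. These are the conventions of \cite{Ku2}; the element $\alpha$ of \cite{CNW} is the inverse of ours. We need the following standard facts \cite{Ra,Ku2}. The tensor $\Delta(\Lambda)$ is non-degenerate, and
$$\Lambda_{(1)}\lambda(S^{-1}\Lambda_{(2)})=1,\qquad S^2\Lambda=\alpha(g)\Lambda,\qquad\lambda S^2=\alpha(g)\lambda.$$
By Radford's formula for $S^4$, the \emph{tilt map} has the two expressions
\begin{equation}\label{E:T}
T(h)=\alpha(h_{(1)})\,S^{-2}(h_{(2)})\,\alpha^{-1}(h_{(3)})=g^{-1}S^2(h)g.
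\end{equation}
It is a Hopf algebra automorphism fixing $\Lambda$ and $\lambda$.

For $X\in\modH$ we identify the space $X^{[k]}$ with $X$ or its dual. Then $h$ acts on it as $S^{-k}(h)$, transposed when $k$ is odd. The linear map underlying a planar graph is the contraction of the tensors in its coupons. We write $R_h$ for the action of $h$.

\begin{lemma}\label{L:Hopf}
In $\modH$ we may take $D=\kk$ with the action $\alpha$. The following identities then hold for the underlying linear maps.
\begin{enumerate}
\item For a projective $P$ and dual bases $x_i,y_i$, we have $\sum_ix_iy_i=R_\Lambda$ on $P$.
\item $r_X=R_g$. In particular $q=\alpha(g)$.
\item The partial trace of $(R_h\ot P)\chi_P$ over $G$ is $\lambda(h)\Id_P$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the regular module, $\Hom(\unit,H)=\kk\Lambda$ and $\Hom(H,D)=\kk\alpha$. Left multiplication by $h$ acts on both lines by $\alpha(h)$. So $\brk{\alpha,\Lambda}=1$ extends to a natural perfect pairing on all projective modules. Claim (1) holds for $P=H$ because $h\Lambda=\alpha(h)\Lambda$, and then for all $P$ by naturality.

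Being natural, $r$ is the action of some $u\in H$. In \eqref{E:rot}, $x'$ is the flip of $x$ and $y'(p\ot z)=y(zS(u)\ot p)$. As $x_i',y'_i$ are again dual bases, claim (1) with $X=P=H$ gives
$$\Lambda_{(2)}\ot S(u)\Lambda_{(1)}=\Lambda_{(1)}\ot S^{-2}(\Lambda_{(2)}).$$
Applying $\lambda\ot\Id$ we get $S(u)g=1$, so $u=g$.

Let $\pi(h)\in\End_\kk(P)$ be the partial trace in (3). By (1), Formula \eqref{E:chrom} with $X=H$ says that $\Lambda_{(1)}\ot\pi(S^{-1}\Lambda_{(2)})=1\ot\Id_P$. Since $\Delta(\Lambda)$ is non-degenerate, this equation has only one solution $\pi$, and $\lambda(\cdot)\Id_P$ is a solution.
\end{proof}

\subsection{Kuperberg's formula}
We recall the construction of \cite{Ku2}; see also \cite{CC,CNW}. Let $\Sigma$ be a Heegaard surface of $M$, oriented by the normal $\mathbf n$ pointing from the lower handlebody to the upper one. Take minimal systems of oriented lower circles $\eta$ and upper circles $\mu$. A framing $f=(b_1,b_2,b_3)$ is described on $\Sigma$ by two pieces of data.

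The first is a vector field $b$ on $\Sigma$. It has a zero of index $-1$ on each circle, called the base point, whose outgoing directions are tangent to the circle. It has one further zero $\infty$, of index $2$. Away from the zeros, $b_1=b$. At the lower base points $b_1=-\mathbf n$, and at the upper ones $b_1=\mathbf n$.

The second is the set of \emph{twist fronts}, the curves along which $b_2=\mathbf n$. Let $\phi\in\R/\Z$ be the angle from $-\mathbf n$ to $b_2$ about $b_1$, measured in full turns. We may assume that $\phi=0$ outside thin neighborhoods of the fronts. The function $\phi$ has winding number $-1$ around a lower base point and $+1$ around an upper one. Orient the fronts so that $\phi$ increases by $1$ from their left to their right. They are then disjoint circles and arcs, and each arc runs from a lower base point to an upper one.

Let $c$ be a Heegaard circle and $p$ a crossing on it. Denote by $\theta_c(p)$ the counterclockwise rotation, in full turns, of the tangent of $c$ relative to $b$ from the base point to $p$. Let $\theta(c)\in\frac12+\Z$ be the total rotation. Push each $\eta$ off its base point to the left and each $\mu$ to the right, obtaining circles $\eta^+$ and $\mu^+$. Let $n_c(p)$ and $n(c)$ be the variations of $\phi$ along $c^+$, up to $p$ and in total. Kuperberg's total twist $\phi(c)$ is $n(c)-\frac12$. His conditions $\theta(\eta)=\phi(\eta)$ and $\theta(\mu)=-\phi(\mu)$ for the data to define a framing thus read
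\begin{equation}\label{E:adm}
n(\eta)=\tfrac12+\theta(\eta),\qquad n(\mu)=\tfrac12-\theta(\mu).
\end{equation}

For a lower circle $\eta$ with successive crossings $p_1,\dots,p_m$ put
$$\Lambda_{p_1}\ot\dots\ot\Lambda_{p_m}=\Lambda_{(1)}\ot\dots\ot\Lambda_{(m)}\;\alpha^{n(\eta)}(\Lambda_{(m+1)}).$$
For $p\in\eta\cap\mu$ put $s(p)=2(\theta_\eta(p)-\theta_\mu(p))+\frac12$. Kuperberg's invariant is
\begin{equation}\label{E:Ku}
\Ku_H(M,f)=\prod_\mu\lambda\Big(\prod_{p\in\mu}S^{s(p)}T^{\,n_\eta(p)-n_\mu(p)}(\Lambda_p)\cdot g^{n(\mu)}\Big),
\end{equation}
where the inner product is taken from left to right along $\mu$. A different convention for starting the count $n_c(p)$ shifts it by a constant on each circle. This has no effect, because $T$ fixes $\Lambda$ and $\lambda$.

\subsection{Proof of Theorem \ref{T:Ku}}
Write $\doteq$ for equality up to a power of $q$ whose exponent does not depend on $H$. By the last claim of Theorem \ref{T:TQFT}, it suffices to find a framing $f''$, independent of $H$ and homotopic to $f$ outside a ball, such that $\K_{\modH}(M,f'')\doteq\Ku_H(M,f)$.

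\medskip\noindent\textbf{Step 1.} \emph{Two framings of $\Sigma$.}

Let $v_+$ and $v_-$ be the field $b$ turned by $-2\pi\phi$ and by $2\pi\phi$, respectively. The field $v_+$ has index $0$ at the lower base points, $-2$ at the upper ones and $2$ at $\infty$. After smoothing, it is the field of a regular framing $f_+$ with a negative pole at each upper base point and a positive pole at $\infty$. In the same way $v_-$ gives a framing $f_-$, whose negative poles are the lower base points.

Tilting $b_1$ down to $-\mathbf n$ carries $b_2$ to $-v_+$. So $f_+$ is homotopic to $f|_\Sigma$ away from finitely many points, and hence on all of $\Sigma$, since $\pi_2(\SO(3))=0$.

The framings $f_+$ and $f_-$ differ only near the fronts. They are joined by a homotopy $h$ supported there whose tangle projects onto the fronts, up to curls. Near an arc, $h$ drags the negative pole from the upper base point to the lower one. Near a circle, the two fields differ by two full turns across it; here $h$ creates a pair of poles, moves one of them around the circle, and cancels them. The orientation of the tangle is that of the fronts, because the angle from $v_+$ to $v_-$ increases by two turns from left to right across each of them.

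Relative to $b$, the circles $\mu^+$ and $\eta^+$ have rotation numbers $\theta(\mu)+\frac12$ and $\theta(\eta)-\frac12$. By \eqref{E:adm}, $\mu^+$ has rotation number $+1$ relative to $v_+$, and $\eta^+$ has rotation number $-1$ relative to $v_-$.

\medskip\noindent\textbf{Step 2.} \emph{The framing $f''$.}

Take $B'$ in the upper handlebody. Decompose $M^\circ$ into 1-handles with belt circles $\mu$, a collar of $\Sigma$, 2-handles attached along the circles $\eta^+$, and a 3-handle.

Call a homotopy of framings \emph{tame} if it stays regular. A framing of an annulus with at most one pole is determined, up to tame homotopy, by the presence and sign of the pole and by the rotation number of one boundary circle. A framed sphere with a single pole is tamely homotopic to the standard one. A tame homotopy only carries a graph along, up to curls in the tails, which contribute powers of $q$.

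By Step 1, an annulus around $\mu$ containing $\mu^+$ and the base point carries, for $f_+$, the framing of the annulus in the model 1-handle, up to tame homotopy. Likewise an annulus around $\eta^+$ carries, for $f_-$, the framing of the model cylinder. So we can give all 1- and 2-handles their model framings, and frame the collar by $h$.

The sphere preceding the 1-handles has the single pole $\infty$. We connect it tamely to the standard sphere and use $f_0$ on $B'$. On the sphere following the 2-handles, each new positive pole lies on the right of its circle $\eta^+$, as does the base point of $\eta$. We cancel these two poles along a meridian of the new hemisphere. Only $\infty$ remains, and we connect tamely to the standard ball. This defines $f''$.

The framings $f''$ and $f$ are homotopic on $\Sigma$. Since $H^1(M;\Z/2)\to H^1(\Sigma;\Z/2)$ is injective, they give the same spin structure, and so they are homotopic outside a ball.

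\medskip\noindent\textbf{Step 3.} \emph{The graph.}

Take $O=O(y,x)$ with $\brk{y,x}=1$, placed near $\infty$, and let $P$ be the color of its middle edge. Pull fingers of this edge to the 1-handles, drill, and transport along $h$. The resulting graph on $(\Sigma,f_-)$ has a $G$-edge along each $\mu^+$, starting and ending at a coupon $\chi_P$ next to the base point. It also has a $D$-edge along each front, passing over everything it meets. An arc front runs from its pole to one of the coupons $\chi_P$.

Merge the edges crossing each $\eta^+$ in their order from the base point, adding a finger of $P$ if there is no $\I$-edge among them, and cut. Cancelling the poles joins the $D$-leg of each new coupon $y_i$ to a front, with no new crossings. Up to a power of $q$ we are left with $O(y,\kappa x)$, where $\kappa\in\End(P)$ is the value of a planar graph. It remains to show that $\kappa\doteq\Ku_H(M,f)\Id_P$.

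\medskip\noindent\textbf{Step 4.} \emph{The contraction.}

We compute $\kappa$ as a linear map. By Lemma \ref{L:Hopf}(1), the pair of coupons at $\eta^+$ distributes the Sweedler components of $\Lambda$ over the edges crossing $\eta^+$. A front crossing $\eta^+$ evaluates $\alpha^{\pm1}$ on its component. By Lemma \ref{L:Hopf}(2), a front crossing $\mu^+$ puts $g^{\pm1}$ on the $G$-edge. In both cases the exponent is the variation of $\phi$ along the Heegaard circle at that crossing.

Consider $p\in\eta\cap\mu$. The homotopy $h$ is stationary near $p$, so we may compute the color there using $v_+$. The edge has the color $G$ for the lift $\theta_\mu(p)+n_\mu(p)+c_\mu$. The angle from $v_-$ to the tangent of $\eta^+$, lifted continuously from the base point, is $\theta_\eta(p)-n_\eta(p)+c_\eta$. Here $c_\mu$ and $c_\eta$ are integers independent of $p$ and $H$, and we normalize the second lift to be $-\frac14$ at the place where the edges are merged. So in the merged edge this strand stands for $G^{[k]}$, with
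$$k=2\big(\theta_\mu(p)+n_\mu(p)+c_\mu\big)-2\big(\theta_\eta(p)-n_\eta(p)+c_\eta\big)-\tfrac12 .$$
The component of $\Lambda$ at $p$ acts on it through $S^{-k}$. The constants $c_\eta$ and $c_\mu$ only replace $\Lambda$ by $S^{2c_\eta}\Lambda$ and, below, $\lambda$ by $\lambda S^{-2c_\mu}$. These are powers of $q$, so we drop them. The operator at $p$ is then
\begin{equation}\label{E:bead}
S^{\,s(p)-2n_\eta(p)-2n_\mu(p)} .
\end{equation}

By Lemma \ref{L:Hopf}(3), each $G$-loop with its coupon contributes $\Id_P$ times $\lambda$ of the product of the elements on the loop. As we use right modules, the product is taken from left to right. The fingers of $P$ now carry no coupons $\chi_P$. The elements on the two sides of a finger cancel in pairs, starting from its tip, because $\ev$ and $\coev$ are $H$-linear. So the fingers can be removed.

Finally, move all factors $\alpha^{\pm1}$ to the end of each $\eta$, and all factors $g^{\pm1}$ to the end of each $\mu$. There they give the factors $\alpha^{n(\eta)}$ and $g^{n(\mu)}$ of \eqref{E:Ku}. The first move applies to the component at $p$ the $n_\eta(p)$-th power of $z\mapsto\alpha(z_{(1)})z_{(2)}\alpha^{-1}(z_{(3)})$. The second applies the $n_\mu(p)$-th power of $z\mapsto gzg^{-1}$. By \eqref{E:T} these two maps are $TS^2$ and $T^{-1}S^2$. Composing with \eqref{E:bead} we obtain
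$$S^{s(p)}\,T^{\,n_\eta(p)-n_\mu(p)},$$
which is the operator in \eqref{E:Ku}. Hence $\kappa\doteq\Ku_H(M,f)\Id_P$. \qed

\begin{thebibliography}{CGPV2}
\bibitem[BW]{BW} J. Barrett, B. Westbury, \emph{Invariants of piecewise-linear 3-manifolds}, Trans. Amer. Math. Soc. 348 (1996).
\bibitem[BCG]{BCG} N. Bridges, S. Cui, N. Geer, \emph{Chromatic spherical and renormalized Reshetikhin--Turaev invariants for Drinfeld centers}, arXiv:2611.06708.
\bibitem[Ce1]{Ce1} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.
\bibitem[Ce2]{Ce2} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970).
\bibitem[CC]{CC} L. Chang, S. X. Cui, \emph{On two invariants of three manifolds from Hopf algebras}, arXiv:1710.09524.
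\bibitem[CNW]{CNW} L. Chang, S.-H. Ng, Y. Wang, \emph{Generalizations of Frobenius--Schur indicators from Kuperberg invariants}, arXiv:2506.07409.
\bibitem[CWZ]{CWZ} L. Chang, Y. Wang, S. Zhai, \emph{On the gauge invariance of the Kuperberg invariant of certain high genus framed 3-manifolds}, arXiv:2601.19485.
\bibitem[CGPT]{CGPT} F. Costantino, N. Geer, B. Patureau-Mirand, V. Turaev, \emph{Kuperberg and Turaev--Viro invariants in unimodular categories}, arXiv:1809.07991.
\bibitem[CGPV1]{CGPV1} F. Costantino, N. Geer, B. Patureau-Mirand, A. Virelizier, \emph{Non compact (2+1)-TQFTs from non-semisimple spherical categories}, arXiv:2302.04509.
\bibitem[CGPV2]{CGPV2} F. Costantino, N. Geer, B. Patureau-Mirand, A. Virelizier, \emph{Chromatic maps for finite tensor categories}, arXiv:2305.14626.
\bibitem[DSS]{DSS} C. Douglas, C. Schommer-Pries, N. Snyder, \emph{Dualizable tensor categories}, Mem. Amer. Math. Soc. 268 (2020).
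\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, \emph{Tensor categories}, Math. Surveys Monogr. 205, Amer. Math. Soc., 2015.
\bibitem[ENO]{ENO} P. Etingof, D. Nikshych, V. Ostrik, \emph{An analogue of Radford's $S^4$ formula for finite tensor categories}, Int. Math. Res. Not. (2004).
\bibitem[FY]{FY} P. Freyd, D. Yetter, \emph{Coherence theorems via knot theory}, J. Pure Appl. Algebra 78 (1992).
\bibitem[FSS]{FSS} J. Fuchs, G. Schaumann, C. Schweigert, \emph{Eilenberg--Watts calculus for finite categories and a bimodule Radford $S^4$ theorem}, Trans. Amer. Math. Soc. 373 (2020).
\bibitem[GKP]{GKP} N. Geer, J. Kujawa, B. Patureau-Mirand, \emph{M-traces in (non-unimodular) pivotal categories}, Algebr. Represent. Theory 25 (2022).
\bibitem[HSS]{HSS} B. Ha\"ioun, W. Stewart, F. Sytilidis, \emph{String nets for twisted pivotal categories}, arXiv:2605.28650.
\bibitem[Ju]{Ju} A. Juh\'asz, \emph{Defining and classifying TQFTs via surgery}, Quantum Topol. 9 (2018).
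\bibitem[KST]{KST} H. Kn\"otzele, C. Schweigert, M. Traube, \emph{Twisted Drinfeld centers and framed string-nets}, Quantum Topol. 15 (2024).
\bibitem[Ku1]{Ku1} G. Kuperberg, \emph{Involutory Hopf algebras and 3-manifold invariants}, Internat. J. Math. 2 (1991).
\bibitem[Ku2]{Ku2} G. Kuperberg, \emph{Non-involutory Hopf algebras and 3-manifold invariants}, Duke Math. J. 84 (1996), arXiv:q-alg/9712047.
\bibitem[Mu]{Mu} M. M\"uger, \emph{From subfactors to categories and topology I}, J. Pure Appl. Algebra 180 (2003).
\bibitem[Ra]{Ra} D. Radford, \emph{Hopf algebras}, World Scientific, 2012.
\bibitem[Re]{Re} J. Reina, \emph{Chromatic spherical invariant and Hennings invariant of 3-dimensional manifolds}, arXiv:2507.06019.
\bibitem[Sa]{Sa} S. Sawin, \emph{Invariants of spin three-manifolds from Chern--Simons theory and finite-dimensional Hopf algebras}, arXiv:math/9910106.
\bibitem[SS]{SS} T. Shibata, K. Shimizu, \emph{Modified traces and the Nakayama functor}, Algebr. Represent. Theory 26 (2023).
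\bibitem[TV]{TV} V. Turaev, O. Viro, \emph{State sum invariants of 3-manifolds and quantum $6j$-symbols}, Topology 31 (1992).
\bibitem[Wa]{Wa} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).
\end{thebibliography}

\end{document}
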